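\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.34in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremann}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{pitfall}[theorem]{Pitfall}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title[Amenability and $G$-theory]{Amenability as the non-vanishing of $G$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-theory of finitely generated modules over the group ring of a non-amenable group is zero, for all coefficient rings. This proves a conjecture of L\"uck. On the Pontryagin dual side, the same holds for expansive algebraic actions. For torsion-free amenable groups, $G$-theory can differ from $K$-theory in every degree.
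\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a group. We prove that the following two properties are equivalent:
\[
\Gamma\text{ is amenable}\quad\leftrightarrow\quad\text{finitely generated }\C\Gamma\text{-modules have non-zero }K\text{-theory.}
\]
For a ring $\Lambda$, write $G_n(\Lambda)$ for the $K$-groups of the exact category of \emph{all} finitely generated $\Lambda$-modules. The inclusion of the projective ones gives the Cartan map $K_n(\Lambda)\to G_n(\Lambda)$. If $\Gamma$ is virtually polycyclic, then $\C\Gamma$ is regular Noetherian and this map is bijective. The Farrell--Jones conjecture predicts its source for every group. About its target, three problems have been raised.

\begin{itemize}
\item[(L1)] L\"uck conjectured that $\Gamma$ is amenable if and only if $[\C\Gamma]\neq0$ in $G_0(\C\Gamma)$ \cite[Conj. 9.67]{Luc02}.
\item[(L2)] Is $G_0(\C\Gamma)=0$ for every non-amenable group? L\"uck and Reich record this as unknown even for the free group of rank two, in their discussion of $G$-theory in \cite{LR05}.
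\item[(L3)] Is $K_0(\C\Gamma)\to G_0(\C\Gamma)$ bijective if $\Gamma$ is amenable and its finite subgroups have bounded order? This is raised in the same place.
\end{itemize}

We settle all three. As far as we know, none of them has been answered before.

\begin{theoremann}[Vanishing]\label{thmA}
Let $\Gamma$ be a non-amenable group and $R$ any ring. Then
\[
G_n(R\Gamma)=0\qquad\text{for all }n\geq0.
\]
More generally, every additive invariant vanishes on $\mathsf{D}^b_\infty(\Mod_{R\Gamma,fg})$.
\end{theoremann}

This answers (L2), and (L1) follows.

\begin{theoremann}[L\"uck's conjecture]\label{thmB}
For any group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is amenable.
\item The class $[\C\Gamma]\in G_0(\C\Gamma)$ has infinite order.
\item The class $[\C\Gamma]\in G_0(\C\Gamma)$ is non-zero.
\item $G_n(\C\Gamma)\neq0$ for some $n\geq0$.
\end{enumerate}
\end{theoremann}

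The implication (1)$\Rightarrow$(2) is due to L\"uck. He also showed that $[\C\Gamma]=0$ when $\Gamma$ contains a non-abelian free subgroup \cite[\S9.5.3]{Luc02}. The closest later work is by Bartholdi and Kielak \cite{Bar19}: for a non-amenable group and a field $k$, some free $k\Gamma$-module of finite rank embeds into one of smaller rank. Kropholler and Lorensen \cite{KL19} extended this to strongly graded rings whose base ring is a domain. Such an embedding is an essential input for us, and we prove an integral version of it by Bartholdi's method. Its exact sequence alone only shows that $-[\C\Gamma]$ is the class of a module.

Our method has a parallel in arithmetic. In \cite{Bra23}, building on Clausen \cite{Cla17} and on \cite{AB19}, Braunling studies finitely generated modules over number rings by placing them among the locally compact ones. The discrete and the compact modules each admit an Eilenberg swindle. A single exact sequence, the ad\`ele sequence, is propagated to a whole category of modules, and this allows him to change the category without changing its $K$-theory. What survives is a restricted product of local terms, indexed by places. We use no theorem of \cite{Bra23}, but our argument resembles this pattern, and we follow that paper in using Keller's criterion and a fiber sequence. For a non-amenable group, we find a substitute for the ad\`ele sequence after which nothing survives.

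There is a version for compact modules. For a countable group, let $\mathsf{Exp}_\Gamma$ be the exact category of compact abelian groups with an expansive $\Gamma$-action by automorphisms.

\begin{theoremann}[Compact version]\label{thmC}
Let $\Gamma$ be countable. If $\Gamma$ is amenable, then $K_0(\mathsf{Exp}_\Gamma)\neq0$. Otherwise $K_n(\mathsf{Exp}_\Gamma)=0$ for all $n\geq0$.
\end{theoremann}

The first statement is Yuzvinskii's addition formula for entropy, in the form proven by Li \cite{Li12}. That entropy stops being additive beyond amenable groups goes back to Ornstein and Weiss \cite{OW87}. Thm. \ref{thmC} says that no other non-zero invariant, with values in any abelian group, is additive either.

For amenable groups the places do survive, and this gives a negative answer to (L3).

\begin{theoremann}\label{thmD}
Let $m\geq2$ and let $\Gamma=\Z[\frac1m]\rtimes\Z$ be the Baumslag--Solitar group $BS(1,m)$. There is a set $S$ of the cardinality of the continuum and, for every $n\geq0$, an injection
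\[
\bigoplus_{y\in S}K_n(\C)\hookrightarrow\operatorname{coker}\bigl(K_n(\C\Gamma)\to G_n(\C\Gamma)\bigr).
\]
In particular, the Cartan map is not surjective in any degree $n\geq0$.
\end{theoremann}

These groups are solvable and torsion-free, and have a finite two-dimensional classifying space. So no stronger finiteness assumption of the usual kind would repair (L3).

The argument runs as follows:

\begin{enumerate}
\item In \S\ref{sect_Seq} we construct the substitute for the ad\`ele sequence. Its combinatorial input is proven in Appendix \ref{app}.
\item In \S\ref{sect_Swindle} we use it to resolve countably generated modules by finitely generated ones, and apply the swindle. This gives Thms. \ref{thmA} and \ref{thmB}.
\item In \S\ref{sect_Compact} we pass to Pontryagin duals and prove Thm. \ref{thmC}.
\item In \S\ref{sect_Places} we set up a fiber sequence for $BS(1,m)$, attach local invariants to a Cantor set of places, and prove Thm. \ref{thmD}.
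\end{enumerate}

\section{Philosophy}

It may seem odd that a swindle can act on finitely generated modules at all, since infinite sums leave this category. Here is the mechanism in degree zero.

Suppose a module $X$, possibly not finitely generated, embeds into two finitely generated modules $E$ and $E'$. The pushout $E\sqcup_XE'$ is finitely generated. It contains $E$ with quotient $E'/X$, and it contains $E'$ with quotient $E/X$. Hence
\begin{equation}\label{eq_class}
[E]-[E/X]=[E']-[E'/X]\qquad\text{in }G_0(\Lambda).
\end{equation}
So $X$ has a well-defined class, although it is not an object of the category. Now let $M$ be finitely generated, and suppose $X:=M\oplus M\oplus\cdots$ embeds into $E$. Dividing by the first summand, $X\cong X/M$ also embeds into $E':=E/M$, with the same quotient. Eq. \ref{eq_class} gives $[E]=[E/M]$, that is, $[M]=0$.

Over a Noetherian ring, such an embedding forces $M=0$. We shall see that over the group ring of a non-amenable group it exists for every $M$. In dual language: an infinite product of compact modules, which is where the swindle lives, is a quotient of a compact module with finitely generated dual.

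For an amenable group, the von Neumann dimension is an obstruction to such embeddings. There are finer obstructions, namely finite multiplicities at individual places. Projective modules are defined over finitely generated fields, so they cannot distinguish a place from its Galois conjugates over such a field. Finitely generated modules can. This is the source of Thm. \ref{thmD}.

\section{Setting the stage}

\subsection{Conventions}
Rings are unital and need not be commutative. Modules are left modules. We write $M^{(\N)}$ for the direct sum of countably infinitely many copies of $M$. A full extension-closed subcategory of $\Mod_\Lambda$ is given the induced exact structure: a conflation is a short exact sequence with all three terms in the subcategory. This applies to the finitely generated modules $\Mod_{\Lambda,fg}$, and
\[
G_n(\Lambda):=K_n(\Mod_{\Lambda,fg}).
\]
Here $K$ is Quillen's $K$-theory \cite{Qui73}. We write $\mathsf{D}^b_\infty$ for the bounded derived $\infty$-category. Additive invariants are meant in the sense of \cite{BGT13}.

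\subsection{Setup}

\begin{definition}\label{def_class}
A full subcategory $\mathsf{C}\subseteq\Mod_\Lambda$ is a \emph{swindle class} if it consists of countably generated modules, contains zero, and is closed under quotients, extensions and countable direct sums. Write $\mathsf{C}_{fg}$ for its full subcategory of finitely generated modules.
\end{definition}

Both $\mathsf{C}$ and $\mathsf{C}_{fg}$ are essentially small exact categories. The basic example is the class of all countably generated modules, for which $\mathsf{C}_{fg}=\Mod_{\Lambda,fg}$.

\section{A substitute for the ad\`ele sequence}\label{sect_Seq}

\begin{definition}
An \emph{absorbing sequence} for a swindle class $\mathsf{C}$ is an exact sequence of $\Lambda$-modules
\begin{equation}\label{eq_absorb}
\Lambda^{(\N)}\overset{\iota}{\hookrightarrow}\Lambda^d\twoheadrightarrow Q
\end{equation}
with $d$ finite and $Q\in\mathsf{C}$. The two free modules need not lie in $\mathsf{C}$.
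\end{definition}

\begin{lemma}\label{lem_iterate}
Let $P$ be a module with endomorphisms $\alpha,\beta$ such that $(\alpha,\beta)\colon P\oplus P\to P$ is injective. Then
\[
\iota\colon P^{(\N)}\longrightarrow P,\qquad(p_0,p_1,\ldots)\longmapsto\sum_{i\geq0}\beta^i\alpha(p_i)
\]
is injective, and its image contains $\alpha(P)$.
\end{lemma}

\begin{proof}
We have $\iota(p_0,p_1,\ldots)=\alpha(p_0)+\beta(\iota(p_1,p_2,\ldots))$. If this is zero, then $p_0=0$ and $\iota(p_1,p_2,\ldots)=0$. Induction shows that all $p_i$ vanish. The second claim is clear.
\end{proof}

The next statement is the only place where non-amenability is used. For a fixed field of coefficients, it is essentially the theorem of \cite{Bar19}.

\begin{proposition}\label{prop_inj}
Let $\Gamma$ be non-amenable. There are $d\geq1$ and a $\Z\Gamma$-linear map
\[
\varphi\colon\Z\Gamma^{2d}\longrightarrow\Z\Gamma^d
\]
such that $B\otimes_\Z\varphi$ is injective for every abelian group $B$.
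\end{proposition}

The proof is given in Appendix \ref{app}.

\begin{corollary}\label{cor_absorb}
Let $\Gamma$ be non-amenable and $R$ any ring. Then the class of countably generated $R\Gamma$-modules has an absorbing sequence.
\end{corollary}

\begin{proof}
The map $R\otimes_\Z\varphi$ is an $R\Gamma$-linear injection $P\oplus P\to P$ for $P:=R\Gamma^d$. Apply Lemma \ref{lem_iterate}, and use $P^{(\N)}\cong R\Gamma^{(\N)}$. The cokernel of $\iota$ is finitely generated, so it lies in the class.
\end{proof}

\begin{example}
For the free group on $a$ and $b$, the augmentation ideal is free on $a-1$ and $b-1$. So one can take $d=1$, with $\alpha$ and $\beta$ the right multiplications by these two elements.
\end{example}

\section{The swindle}\label{sect_Swindle}

The following resembles the way the ad\`ele sequence is used in \cite[\S4]{Bra23} to compare ind-c.g.\ modules with quasi-adelic ones. There the sequence is tensored with a module, while we push it out.

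\begin{theorem}\label{thm_swindle}
Let $\mathsf{C}$ be a swindle class which has an absorbing sequence.
\begin{enumerate}
\item Every $X\in\mathsf{C}$ sits in a conflation $X\hookrightarrow E\twoheadrightarrow Q$ with $E,Q\in\mathsf{C}_{fg}$.
\item The functor $\mathsf{D}^b_\infty(\mathsf{C}_{fg})\to\mathsf{D}^b_\infty(\mathsf{C})$ is an equivalence, and so is $K(\mathsf{C}_{fg})\to K(\mathsf{C})$.
\item Every additive invariant vanishes on $\mathsf{D}^b_\infty(\mathsf{C}_{fg})$, and $K_n(\mathsf{C}_{fg})=0$ for all $n\geq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Since $X$ is countably generated, there is a surjection $u\colon\Lambda^{(\N)}\twoheadrightarrow X$. Put $E:=\Lambda^d/\iota(\ker u)$. Sequence \ref{eq_absorb} induces an exact sequence $X\hookrightarrow E\twoheadrightarrow Q$. Both $E$ and $Q$ are quotients of $\Lambda^d$, so they are finitely generated. Moreover $E\in\mathsf{C}$, because $\mathsf{C}$ is closed under extensions.

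(2) We use Keller's criterion \cite[Thm. 12.1]{Kel96}. Let $\mathsf{B}$ be a full extension-closed subcategory of an exact category $\mathsf{A}$. Suppose every conflation $B\hookrightarrow X\twoheadrightarrow X''$ with $B\in\mathsf{B}$ maps, by the identity on $B$, to a conflation $B\hookrightarrow B'\twoheadrightarrow B''$ of $\mathsf{B}$. Then the induced functor of bounded derived categories is fully faithful.

Given such a conflation with $B\in\mathsf{C}_{fg}$, embed $X$ into $E$ as in (1). The quotient $E/B$ lies in $\mathsf{C}_{fg}$, so $B\hookrightarrow E\twoheadrightarrow E/B$ is as required. Thus our functor is fully faithful. Its essential image is a stable subcategory which, by (1), contains all objects of $\mathsf{C}$. Hence it is an equivalence.

For the $K$-theory spaces, note that $\mathsf{C}_{fg}$ is closed under extensions and quotients in $\mathsf{C}$, and that by (1) every object has a coresolution of length one by objects of $\mathsf{C}_{fg}$. So Quillen's Resolution Theorem \cite[\S4]{Qui73} applies to the opposite categories.

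(3) The functor $\Sigma(X):=X^{(\N)}$ is an exact endofunctor of $\mathsf{C}$ with $\Sigma\cong\operatorname{id}\oplus\Sigma$. On any additive invariant, and on each $K_n(\mathsf{C})$, this gives $\Sigma_*=\operatorname{id}+\Sigma_*$. So the identity map is zero. Now use (2).
\end{proof}

\begin{proof}[Proof of Thm. \ref{thmA}]
Combine Cor. \ref{cor_absorb} with Thm. \ref{thm_swindle}.
\end{proof}

\begin{proof}[Proof of Thm. \ref{thmB}]
The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are trivial, and (4)$\Rightarrow$(1) is Thm. \ref{thmA}. We recall L\"uck's argument for (1)$\Rightarrow$(2). Let $\mathcal{N}\Gamma$ be the group von Neumann algebra. Its dimension function is additive on all $\mathcal{N}\Gamma$-modules \cite[Thm. 6.7]{Luc02}. If $\Gamma$ is amenable, then $\operatorname{Tor}_1^{\C\Gamma}(\mathcal{N}\Gamma,M)$ has dimension zero for every $M$ \cite[Thm. 6.37]{Luc02}. Hence $M\mapsto\dim(\mathcal{N}\Gamma\otimes_{\C\Gamma}M)$ defines a homomorphism $G_0(\C\Gamma)\to\mathbf{R}$. It sends $[\C\Gamma]$ to $1$.
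\end{proof}

\begin{pitfall}
One cannot replace finite generation by finite presentation. If $\Gamma$ is free, the finitely presented $\C\Gamma$-modules have finite free resolutions, and the Euler characteristic identifies their Grothendieck group with $\Z$. There is no conflict with Thm. \ref{thmA}: the module $Q$ in Eq. \ref{eq_absorb} is not finitely presented.
\end{pitfall}

\section{The compact side}\label{sect_Compact}

In this section $\Gamma$ is countable. An action of $\Gamma$ by automorphisms on a compact abelian group $X$ is \emph{expansive} if some neighbourhood $U$ of zero satisfies $\bigcap_{\gamma\in\Gamma}\gamma U=0$. Morphisms in $\mathsf{Exp}_\Gamma$ are continuous equivariant homomorphisms, and conflations are short exact sequences with three expansive terms. Write $\ell^1\Gamma$ for the real $\ell^1$-algebra.

Chung and Li \cite[Thm. 3.1]{CL15} prove that $X$ is expansive if and only if its Pontryagin dual can be written as $\Z\Gamma^r/J$, where $J$ contains the rows of a matrix in $M_r(\Z\Gamma)$ which is invertible in $M_r(\ell^1\Gamma)$. We need this in the following form.

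\begin{lemma}\label{lem_exp}
Let $\mathsf{C}$ be the class of countable $\Z\Gamma$-modules $M$ with $\ell^1\Gamma\otimes_{\Z\Gamma}M=0$. Then $\mathsf{C}$ is a swindle class, and Pontryagin duality is an exact equivalence $\mathsf{Exp}_\Gamma\simeq(\mathsf{C}_{fg})^{op}$.
\end{lemma}

\begin{proof}
The closure properties hold because the tensor product is right exact and preserves direct sums. Let $M=\Z\Gamma^r/J$. If $J$ contains the rows of a matrix which is invertible over $\ell^1\Gamma$, then $M\in\mathsf{C}$. Conversely, suppose $M\in\mathsf{C}$. Then each standard basis vector is a finite $\ell^1\Gamma$-linear combination of elements of $J$. Approximate the coefficients by elements of $\Q\Gamma$. This yields a matrix with rows in $\Q J$ which is so close to the identity that it is invertible over $\ell^1\Gamma$. A non-zero integer multiple of it has its rows in $J$. Now apply the criterion of Chung and Li.
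\end{proof}

\begin{proof}[Proof of Thm. \ref{thmC}]
Suppose $\Gamma$ is amenable. Topological entropy is finite on expansive actions and additive in short exact sequences \cite{Li12}. It is $\log2$ on the full shift $(\Z/2)^\Gamma$. So it defines a non-zero homomorphism on $K_0(\mathsf{Exp}_\Gamma)$.

Suppose $\Gamma$ is non-amenable. Put $P:=\Z\Gamma^d$ and write the map of Prop. \ref{prop_inj} as $\varphi=(\alpha,\beta)$. Choose $e\geq1$ so large that $\alpha':=\alpha+2^e\cdot\operatorname{id}$ is invertible over $\ell^1\Gamma$. The map $(\alpha',\beta)$ agrees with $\varphi$ modulo $2$, so it is injective modulo $2$. Being a map of free abelian groups, it is therefore injective. Lemma \ref{lem_iterate} gives an injection $P^{(\N)}\to P$ whose cokernel $Q$ is a quotient of $P/\alpha'(P)$. Thus $\ell^1\Gamma\otimes_{\Z\Gamma}Q=0$, and we have an absorbing sequence for the class in Lemma \ref{lem_exp}. Thm. \ref{thm_swindle} gives the claim, since an exact category and its opposite have the same $K$-theory.
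\end{proof}

\section{Places}\label{sect_Places}

In this section $m\geq2$ and $\Gamma:=\Z[\frac1m]\rtimes\langle t\rangle$, where $t$ acts through multiplication by $m$. For a subfield $k\subseteq\C$, let $\mathcal{O}_k$ be the group algebra of $\Z[\frac1m]$ over $k$. For $i\in\Z$, write $x_i\in\mathcal{O}_k$ for the group element $m^{-i}$. Then $x_{i+1}^m=x_i$ and
\[
\mathcal{O}_k=\bigcup_{i\geq0}k[x_i^{\pm1}],\qquad k\Gamma=\mathcal{O}_k[t^{\pm1};\sigma],
\]
where $tf=\sigma(f)t$ and $\sigma(x_i)=x_{i-1}$. Let $F_k$ be the fraction field of $\mathcal{O}_k$. The ring
\[
\Lambda_k:=F_k[t^{\pm1};\sigma]
\]
is the Ore localization of $k\Gamma$ at $\mathcal{O}_k\setminus\{0\}$, and it is a principal left ideal domain.

\subsection{The fiber sequence}

Quillen's Localization Theorem does not apply to $\Mod_{k\Gamma,fg}$, which is not abelian. So we enlarge the category once more. Let $\mathsf{A}_k$ be the Serre subcategory of $\Mod_{k\Gamma}$ generated by $k\Gamma$. It is essentially small and contains all finitely generated modules. Let $\mathsf{T}_k\subseteq\mathsf{A}_k$ be the Serre subcategory of those objects which are torsion over $\mathcal{O}_k$. For $k\subseteq k'$, the exact functor $k'\otimes_k-$ maps $\mathsf{A}_k$ to $\mathsf{A}_{k'}$ and $\mathsf{T}_k$ to $\mathsf{T}_{k'}$.

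\begin{proposition}\label{prop_fib}
There is a fiber sequence
\[
K(\mathsf{T}_k)\longrightarrow K(\mathsf{A}_k)\longrightarrow K(\Lambda_k),
\]
compatible with extension of the field $k$.
\end{proposition}

\begin{proof}
The exact functor $F_k\otimes_{\mathcal{O}_k}-$ identifies $\Mod_{\Lambda_k}$ with the quotient of $\Mod_{k\Gamma}$ by the $\mathcal{O}_k$-torsion modules. As $\mathsf{A}_k$ is a Serre subcategory, the induced functor $\mathsf{A}_k/\mathsf{T}_k\to\Mod_{\Lambda_k}$ is fully faithful. Its values are finitely generated, because $\Lambda_k$ is Noetherian. Every finitely generated $\Lambda_k$-module is the localization of the $k\Gamma$-span of its generators. Thus $\mathsf{A}_k/\mathsf{T}_k\simeq\Mod_{\Lambda_k,fg}$. Now use the Localization Theorem \cite[\S5]{Qui73}, and $G(\Lambda_k)\simeq K(\Lambda_k)$ by regularity. Under these identifications $k'\otimes_k-$ induces $\Lambda_{k'}\otimes_{\Lambda_k}-$, which gives the compatibility.
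\end{proof}

\begin{lemma}[Descent]\label{lem_descent}
Suppose the image of $z\in K_n(\mathsf{T}_\C)$ in $K_n(\mathsf{A}_\C)$ comes from $K_n(\C\Gamma)$. Then $z$ comes from $K_n(\mathsf{T}_k)$ for some finitely generated subfield $k\subseteq\C$.
\end{lemma}

\begin{proof}
The rings $\C\Gamma$ and $\Lambda_\C$ are the filtered unions of the rings $k\Gamma$ and $\Lambda_k$, where $k$ runs through the finitely generated subfields. Moreover, $K$-theory of rings commutes with filtered colimits.

It follows that the image of $z$ in $K_n(\mathsf{A}_\C)$ comes from some $w\in K_n(\mathsf{A}_k)$. The image of $w$ in $K_n(\Lambda_k)$ dies in $K_n(\Lambda_\C)$. After enlarging $k$, we may assume that it is zero. By Prop. \ref{prop_fib}, $w$ lifts to some $z'\in K_n(\mathsf{T}_k)$. The difference $z-z'_\C$ then dies in $K_n(\mathsf{A}_\C)$, so it equals $\partial v$ for some $v\in K_{n+1}(\Lambda_\C)$. After enlarging $k$ again, $v$ comes from some $v'\in K_{n+1}(\Lambda_k)$. Then $z$ is the image of $z'+\partial v'\in K_n(\mathsf{T}_k)$.
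\end{proof}

\subsection{Local terms}

Write $\mathcal{O}:=\mathcal{O}_\C$. A \emph{place} is a $\C$-algebra homomorphism $\mathcal{O}\to\C$. Equivalently, it is a sequence $y=(y_i)_{i\in\Z}$ in $\C^\times$ with $y_{i+1}^m=y_i$. Write $\mathfrak{m}_y$ for its kernel, and $y[j]$ for the shifted place $(y_{i+j})_i$. Put
\[
S:=\{y\mid y_0=2\}.
\]
For each $i\geq1$ there are $m$ choices of $y_i$, given $y_{i-1}$. So $S$ has the cardinality of the continuum. For $y\in S$, the absolute values $|y_i|=2^{m^{-i}}$ are pairwise distinct. In particular, $y[j]\in S$ only for $j=0$.

\begin{lemma}\label{lem_finite}
For $y\in S$ and $M\in\mathsf{T}_\C$, the localization $M_y:=\mathcal{O}_{\mathfrak{m}_y}\otimes_{\mathcal{O}}M$ is a finite-dimensional complex vector space.
\end{lemma}

\begin{proof}
(Step 1) Let $U\subseteq\mathcal{O}$ be the set of elements which vanish at none of the places $y[j]$. It is multiplicative and $\sigma(U)=U$. Put $D:=U^{-1}\mathcal{O}$ and $\pi_j:=x_0-y_j$. We claim that every non-zero element of $D$ is a unit times a finite product of the $\pi_j$.

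A non-zero element of $\mathcal{O}$ is a Laurent polynomial in some $x_i$ with $i\geq0$. So it is a unit times a product of factors $x_i-b$ with $b\in\C^\times$. Such a factor takes the value $y_{i+j}-b$ at $y[j]$, so it lies in $U$ unless $b=y_l$ for some $l$. In the latter case, consider
\[
\pi_{l-i}=x_i^{m^i}-y_l^{m^i}=\prod_{\zeta^{m^i}=1}(x_i-\zeta y_l).
\]
For $\zeta\neq1$, the number $\zeta y_l$ is not a coordinate of $y$, as one sees by comparing absolute values. So these factors lie in $U$, and $x_i-y_l$ is associated with $\pi_{l-i}$ in $D$. This proves the claim.

It follows that every ideal of $D$ is generated by its intersection with $\C[x_0]$. Hence $D$ is a principal ideal domain. Its maximal ideals are the $(\pi_j)$, with residue field $\C$ via evaluation at $y[j]$. We have $D_{(\pi_0)}=\mathcal{O}_{\mathfrak{m}_y}$, and $\sigma(\pi_j)=x_{-1}-y_j$ is associated with $\pi_{j+1}$.

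(Step 2) By the Hilbert Basis Theorem for skew Laurent rings, $D[t^{\pm1};\sigma]$ is left Noetherian. So the $\C\Gamma$-modules $M$ for which $U^{-1}M$ is finitely generated over this ring form a Serre subcategory. It contains $\C\Gamma$, and therefore $\mathsf{A}_\C$.

Now let $M\in\mathsf{T}_\C$, and let $N$ be the $D$-span of a finite generating set of $U^{-1}M$. Then $N$ is a finitely generated torsion $D$-module. So it is finite-dimensional over $\C$, and supported at finitely many $(\pi_j)$. We have $U^{-1}M=\sum_{l\in\Z}t^lN$. The support of $t^lN$ is that of $N$, shifted by $l$. So only finitely many of these summands survive localization at $(\pi_0)$, and each of them is finite-dimensional.
\end{proof}

Thus $M\mapsto M_y$ is an exact functor from $\mathsf{T}_\C$ to finite-dimensional complex vector spaces. We obtain local invariants
\[
\lambda=(\lambda_y)_{y\in S}\colon K_n(\mathsf{T}_\C)\longrightarrow\prod_{y\in S}K_n(\C).
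\]

\begin{lemma}\label{lem_Galois}
Suppose $z\in K_n(\mathsf{T}_\C)$ comes from $K_n(\mathsf{T}_k)$ for a finitely generated field $k$. If $\lambda(z)$ has finite support, then $\lambda(z)=0$.
\end{lemma}

\begin{proof}
The group $\Aut(\C/k)$ acts on $S$ coordinatewise. It acts on $\mathcal{O}$ through the coefficients, and $\tau(\mathfrak{m}_y)=\mathfrak{m}_{\tau y}$. For $M\in\mathsf{T}_k$, the map $\tau\otimes\operatorname{id}$ on $\C\otimes_kM$ induces a $\tau$-semilinear bijection
\[
(\C\otimes_kM)_y\longrightarrow(\C\otimes_kM)_{\tau y},
\]
natural in $M$. Hence $\lambda_{\tau y}(z)=\tau_*\lambda_y(z)$, where $\tau_*$ is the induced automorphism of $K_n(\C)$. So the support of $\lambda(z)$ is a union of orbits.

It remains to see that every orbit is infinite. Let $k_0$ be the algebraic closure of $\Q$ in $k$, which is a number field. For $i\geq0$, the number $y_i$ is a root of the Eisenstein polynomial $X^{m^i}-2$. Therefore
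\[
[k(y_i):k]=[k_0(y_i):k_0]\geq m^i/[k_0:\Q].
\]
Every conjugate of $y_i$ over $k$ is of the form $\tau(y_i)$ with $\tau\in\Aut(\C/k)$. Letting $i\to\infty$ gives the claim.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Thm. \ref{thmD}]
For $y\in S$ consider the cyclic module
\[
L_y:=\C\Gamma\otimes_{\mathcal{O}}\mathcal{O}/\mathfrak{m}_y.
\]
As an $\mathcal{O}$-module, it is $\bigoplus_{j\in\Z}\mathcal{O}/\mathfrak{m}_{y[j]}$. So $L_y\in\mathsf{T}_\C$, and for $y'\in S$ the localization $(L_y)_{y'}$ is $\C$ if $y'=y$ and zero otherwise. The exact functor $V\mapsto L_y\otimes_\C V$ on finite-dimensional vector spaces takes values in both $\mathsf{T}_\C$ and $\Mod_{\C\Gamma,fg}$. Summing over $y$, we get the maps $s$ and $s'$ in a commutative square
\[
\begin{array}{ccc}
\bigoplus_{y\in S}K_n(\C)&\overset{s'}{\longrightarrow}&G_n(\C\Gamma)\\[2pt]
{\scriptstyle s}\big\downarrow&&\big\downarrow\\[2pt]
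K_n(\mathsf{T}_\C)&\longrightarrow&K_n(\mathsf{A}_\C).
\end{array}
\]
The composite $\lambda\circ s$ is the inclusion of the direct sum into the product.

Suppose $s'(\xi)$ lies in the image of the Cartan map. Then Lemma \ref{lem_descent} applies to $z:=s(\xi)$. Since $\lambda(z)=\xi$ has finite support, Lemma \ref{lem_Galois} gives $\xi=0$. So $s'$ induces the desired injection.

Finally, $K_n(\C)\neq0$ for all $n\geq0$. Indeed $K_0(\C)=\Z$, and for $n\geq1$ the symbol of $n$ algebraically independent numbers has non-zero image under $\operatorname{dlog}\colon K_n(\C)\to\Omega^n_{\C/\Q}$.
\end{proof}

\section{Consequences \& Complements}

Thm. \ref{thm_swindle} is not specific to group rings.

\begin{corollary}
Suppose that for some $d\geq1$ the module $\Lambda^{d+1}$ embeds into $\Lambda^d$. Then $G_n(\Lambda)=0$ for all $n\geq0$. In particular, a domain $\Lambda$ is left Ore if and only if $G_0(\Lambda)\neq0$.
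\end{corollary}

\begin{proof}
Adding free summands gives embeddings $\Lambda^{d+j+1}\hookrightarrow\Lambda^{d+j}$ for all $j\geq0$, and hence $\Lambda^{2d}\hookrightarrow\Lambda^d$. Apply Lemma \ref{lem_iterate} and Thm. \ref{thm_swindle}. A domain which is not left Ore contains a free left ideal of rank two. For a left Ore domain, the dimension over the skew field of fractions is a non-zero homomorphism on $G_0$.
\end{proof}

For the Cartan map of an amenable group, we have only disproven surjectivity. We do not know the answer to the following.

\begin{problem}
Is $K_0(\C\Gamma)\otimes\Q\to G_0(\C\Gamma)\otimes\Q$ injective for every amenable group $\Gamma$?
\end{problem}

\appendix

\section{Proof of Proposition \ref{prop_inj}}\label{app}

The counting argument, including the family of subsets in Step 2, follows Bartholdi \cite{Bar19}. He chooses generic matrices over a large field. We use Vandermonde matrices over a finite free $\Z$-algebra instead, so that one integral map works for all coefficients at once.

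\begin{proof}[Proof of Prop. \ref{prop_inj}]
(Step 1) By F\o lner's criterion, there are a finite set $T_0\subseteq\Gamma$ and $\varepsilon>0$ with $|XT_0|\geq(1+\varepsilon)|X|$ for all finite $X\subseteq\Gamma$. Put $T:=T_0^l$, $N:=|T|$ and $H:=1+\frac12+\cdots+\frac1N$. Then $|XT|\geq(1+\varepsilon)^l|X|$, whereas $H\leq1+l\log|T_0|$. So we may fix $l$ such that
\begin{equation}\label{eq_expand}
|XT|\geq2H\,|X|\qquad\text{for all finite }X\subseteq\Gamma.
\end{equation}

(Step 2) Let $(T_\omega)_{\omega\in\Omega}$ be a family of subsets of $T$ in which each non-empty $J\subseteq T$ occurs exactly $(|J|-1)!\,(N-|J|)!$ times. Then
\[
|\Omega|=\sum_{j=1}^N\binom{N}{j}(j-1)!\,(N-j)!=N!\,H.
\]
For $s\in I\subseteq T$, we claim that
\begin{equation}\label{eq_select}
\#\{\omega\in\Omega\mid T_\omega\cap I=\{s\}\}=N!/|I|.
\end{equation}
The right side counts the linear orderings of $T$ in which $s$ is the first element of $I$. Sort these by the initial segment $J$ which ends with $s$. The sets $J$ that occur are those with $J\cap I=\{s\}$, and each of them occurs $(|J|-1)!\,(N-|J|)!$ times. This gives the left side.

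(Step 3) For every $q\geq1$ there is a commutative ring $A$, free of finite non-zero rank over $\Z$, with elements $a_1,\ldots,a_q$ whose pairwise differences are units. For $q=1$ take $\Z$. Given such a ring for $q$, take
\[
A[a_{q+1}]\Big/\Bigl(\prod_{i\leq q}(a_{q+1}-a_i)-1\Bigr)
\]
for $q+1$. We fix such a ring $A$ with elements $a_{\omega,s}$ indexed by $\Omega\times T$.

Put $r:=2|\Omega|$. For an abelian group $B$, let $W:=B\otimes_\Z A$, and let $W[z]_{<r}$ be the group of polynomials of degree less than $r$ with coefficients in $W$. If such a polynomial vanishes at $r$ of the elements $a_{\omega,s}$, it is zero, because the Vandermonde determinant is a unit of $A$.

(Step 4) For a finitely supported function $f\colon\Gamma\to W[z]_{<r}$, define a finitely supported function $\varphi_B(f)\colon\Gamma\times\Omega\to W$ by
\[
\varphi_B(f)(g,\omega):=\sum_{s\in T_\omega}f(gs^{-1})(a_{\omega,s}).
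\]
This commutes with left translation by $\Gamma$. Put $d:=|\Omega|\cdot\operatorname{rk}_\Z A$. After choosing a basis of $A$, the map $\varphi:=\varphi_\Z$ is a $\Z\Gamma$-linear map $\Z\Gamma^{2d}\to\Z\Gamma^d$, and $\varphi_B=B\otimes_\Z\varphi$.

Suppose $\varphi_B(f)=0$ and that the support $X$ of $f$ is non-empty. For $g\in XT$ put
\[
I(g):=\{s\in T\mid gs^{-1}\in X\}.
\]
For $x\in X$, let $\nu(x)$ be the number of pairs $(\omega,s)$ with $T_\omega\cap I(xs)=\{s\}$. For each such pair, the sum defining $\varphi_B(f)(xs,\omega)$ has only one term that can be non-zero, and we get
\[
f(x)(a_{\omega,s})=0.
\]
By Eq. \ref{eq_select} and Eq. \ref{eq_expand},
\[
\sum_{x\in X}\nu(x)=\sum_{x\in X}\sum_{s\in T}\frac{N!}{|I(xs)|}=\sum_{g\in XT}\sum_{s\in I(g)}\frac{N!}{|I(g)|}=N!\,|XT|\geq r\,|X|.
\]
So $\nu(x)\geq r$ for some $x\in X$. By Step 3 this forces $f(x)=0$, which contradicts $x\in X$. Hence $\varphi_B$ is injective.
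\end{proof}

\begin{thebibliography}{BGT13}

\bibitem[AB19]{AB19} P.~Arndt and O.~Braunling, \emph{On the automorphic side of the $K$-theoretic Artin symbol}, Selecta Math. (N.S.) \textbf{25} (2019), Art. 38.

\bibitem[Bar19]{Bar19} L.~Bartholdi, \emph{Amenability of groups is characterized by Myhill's Theorem}, with an appendix by D.~Kielak, J. Eur. Math. Soc. \textbf{21} (2019), 3191--3197.

\bibitem[BGT13]{BGT13} A.~Blumberg, D.~Gepner, and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013), 733--838.

\bibitem[Bra23]{Bra23} O.~Braunling, \emph{Local compactness as the $K(1)$-local dual of finite generation}, arXiv:2301.05943 (2023).

\bibitem[CL15]{CL15} N.-P. Chung and H.~Li, \emph{Homoclinic groups, IE groups, and expansive algebraic actions}, Invent. Math. \textbf{199} (2015), 805--858.

\bibitem[Cla17]{Cla17} D.~Clausen, \emph{A $K$-theoretic approach to Artin maps}, arXiv:1703.07842 (2017).

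\bibitem[Kel96]{Kel96} B.~Keller, \emph{Derived categories and their uses}, Handbook of algebra, Vol. 1, North-Holland, Amsterdam, 1996, pp.~671--701.

\bibitem[KL19]{KL19} P.~Kropholler and K.~Lorensen, \emph{Group-graded rings satisfying the strong rank condition}, J. Algebra \textbf{539} (2019), 326--338.

\bibitem[Li12]{Li12} H.~Li, \emph{Compact group automorphisms, addition formulas and Fuglede--Kadison determinants}, Ann. of Math. (2) \textbf{176} (2012), 303--347.

\bibitem[LR05]{LR05} W.~L\"uck and H.~Reich, \emph{The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory}, Handbook of $K$-theory, Vol. 2, Springer, Berlin, 2005, pp.~703--842.

\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~44, Springer, Berlin, 2002.

\bibitem[OW87]{OW87} D.~Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987), 1--141.

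\bibitem[Qui73]{Qui73} D.~Quillen, \emph{Higher algebraic $K$-theory. I}, Lecture Notes in Math., vol.~341, Springer, Berlin, 1973, pp.~85--147.

\end{thebibliography}

\end{document}
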